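# Power maps and iterated suspensions of spheres at the prime 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $N$ odd, let $r(N,m)$ be the least $r$ such that the $2^r$-th power map on some iterated loop space of $S^{N+2m}$ factors through the $2m$-fold suspension from $S^N$. We determine $r(N,m)$ for $m\le 4$ and all large $N$. For the eightfold suspension the least such power is $64$, the bound of James and Selick, rather than the value $16$ predicted by the metastable range. We also prove that for every $m$ there are infinitely many $N$ with $r(N,m)>m$. So the factorization theorem of Cohen, Moore and Neisendorfer fails at the prime $2$, however many suspensions are taken together. The proofs use the Goodwillie tower and a trace with values in topological modular forms.

## 1. Introduction and statements of results

Toda's composition methods [T1] have given the $2$-primary homotopy groups of spheres and of the rotation groups $R_n$ in a long range. Hirato, Lee, Miyauchi, Mukai and Ohara [HLMMO] determined $\pi_{23}(R_n)$ and $\pi_{24}(R_n)$, comparing the fibrations $R_n\to R_{n+1}\to S^n$ with the EHP sequence. Their work is continued in [YHLMMO]. Behind the orders of the elements in such tables lies a question that concerns all degrees at once: by what power of $2$ must one multiply a homotopy class to make it desuspend a given number of times?

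All spaces and spectra are localized at $2$, and $N$ is an odd positive integer. We denote by $r(N,m)$ the least $r$ for which, for some $k\ge1$, the $2^r$-th power map on $\Omega^{k+2m}S^{N+2m}$ is homotopic to a composite
$$
\Omega^{k+2m}S^{N+2m}\longrightarrow \Omega^kS^N\xrightarrow{\ E^{2m}\ }\Omega^{k+2m}S^{N+2m}.
$$

At an odd prime the analogous number is $m$, by Cohen, Moore and Neisendorfer [CMN], [N]. This is how they obtained the exponents of spheres. At $2$, the theorems of James [J] and Selick [Se], in the space-level forms of [Co] and [Ri], give
$$
r(N,1)\le 2,\qquad r(N,1)\le 1\ \text{ if } N\equiv 3 \bmod 4. \tag{1.1}
$$
Composing these factorizations, we obtain $r(N,m)\le s(N,m)$, where
$$
s(N,m)=\begin{cases}\lceil 3m/2\rceil & (N\equiv1\bmod 4),\\ \lfloor 3m/2\rfloor & (N\equiv 3\bmod 4).\end{cases}\tag{1.2}
$$

There are good reasons to expect a smaller value. In the metastable range, the fibre of $E^{2m}:S^N\to\Omega^{2m}S^{N+2m}$ is modelled by the Stiefel manifold $R_{N+2m}/R_N$, and hence by the stunted projective space $P_N^{N+2m-1}$. By Mahowald [Ma], this projective space also computes the $v_1$-periodic homotopy of the fibre. When $4\mid m$ its stable order is $2^m$ [T2]. This suggests $r(N,4)=4$, whereas (1.2) gives $6$.

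The equality $r(N,4)=4$ for all $N$ would be the $2$-primary counterpart of the theorem of Cohen, Moore and Neisendorfer. It would also give the Barratt–Mahowald conjecture, that the stable order of $P^{2n}$ annihilates the $2$-torsion of $\pi_*(S^{2n+1})$, exactly when $4\mid n$ and up to a bounded factor in general. We prove that the equality is false, and that the classical bound is the correct one.

**Theorem 1.1.** *For all sufficiently large odd $N$, we have*
$$
r(N,m)=s(N,m)\qquad (1\le m\le 4).
$$
*In particular, $64$ is the least power of $2$ which factors through the eightfold suspension. Moreover, if $m\equiv4\bmod 8$, then $r(N,m)\ge m+2$ for all sufficiently large odd $N$.*

Taking more suspensions together does not restore the odd-primary value.

**Theorem 1.2.** *Let $m\ge1$. Put $m'=m$ if $m$ is even and $m'=m+1$ if $m$ is odd. Then $r(N,m)\ge m+1$ for all sufficiently large $N\equiv1\bmod 2m'$.*

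**Corollary 1.3.** *Let $N$ be odd and sufficiently large, and let $F$ be the fibre of $E^8:S^N\to\Omega^8S^{N+8}$.*

1. *The $32$-nd power map is essential on every iterated loop space of $F$.*
2. *For every $k\ge 1$ there are a finite complex $A$ and an element $\alpha\in[\Sigma^{k+8}A,S^{N+8}]$ such that $32\alpha\notin E^8[\Sigma^kA,S^N]$.*

Thus the exponent of $F$ is not determined by its $v_1$-periodic homotopy, which is annihilated by $16$.

These results rule out a proof of the Barratt–Mahowald bound by iterating a factorization of degree $2^m$. They do not decide the conjecture itself. We do not obtain an explicit threshold for $N$, we do not show that $A$ can be taken to be a sphere, and $r(N,m)$ remains undetermined for $m>4$.

We outline the method. At chromatic height $h$, the Goodwillie tower of $S^N$ has a last layer. For large $N$ this layer splits off modulo any given power of the maximal ideal (§3). In Morava $E$-homology, the double suspension acts on it as $2$ times a unit (§4). At height $2$ the layer has rank $2$, and the unit belonging to the eightfold suspension is essentially $\Delta^{-1}$, where $\Delta$ is the discriminant. A factorization of degree $16\cdot2^c$ therefore has trace $2\cdot2^c\Delta$, up to a unit. The least multiple of $\Delta$ which is a topological modular form at $2$ is $8\Delta$, so $c\ge2$ (§5). Theorem 1.2 uses Real orientations at height $\nu_2(m')$ (§6).

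The description of the tower is due to Arone, Dwyer and Mahowald [AM], [AD]. Its Morava $E$-homology was studied by Behrens and Rezk [BR] and by Zhu [Z], and Lemma 4.1 belongs to that circle of ideas. Lemma 3.2 is a form of a splitting theorem of Heuts [He], and rests on Kuhn's theorem [K1].

## 2. Recollection of fundamental facts

After sufficient looping, factorizations can be composed. Hence
$$
r(N,m+l)\le r(N,m)+r(N+2m,l). \tag{2.1}
$$

Fix a height $h\ge1$. We write $\widehat X$ for the $K(h)$-localization of a spectrum $X$, and $\Phi$ for the $K(h)$-localized Bousfield–Kuhn functor [Bo], [K2]. It sends pointed spaces to $K(h)$-local spectra, preserves finite homotopy limits, and satisfies $\Phi\Omega^\infty X\simeq\widehat X$. In particular it sends the $2^r$-th power map of a loop space to multiplication by $2^r$.

Let $P_n$ be the $n$-th Goodwillie approximation of the identity functor. The fibre of $P_nX\to P_{n-1}X$ is $\Omega^\infty D_nX$, where
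$$
D_nX=(\partial_n\wedge X^{\wedge n})_{h\Sigma_n}.
$$
So there is a natural map $\iota:\widehat{D_nX}\to\Phi P_nX$. By [AM], the natural map
$$
\Phi S^N\longrightarrow\Phi P_{2^h}S^N \tag{2.2}
$$
is an equivalence for odd $N$.

Put $\Gamma=(\mathbb Z/2)^h$ and $\mathrm{Aff}=\Gamma\rtimes GL_h(\mathbb F_2)$. Let $\bar\rho$ be the reduced real permutation representation of $\mathrm{Aff}$ on the set $\Gamma$; it has dimension $2^h-1$. Let $L(h)_N$ be the summand of the Thom spectrum $B\Gamma^{N\bar\rho}$ defined by the Steinberg idempotent of $GL_h(\mathbb F_2)$. By [AD], for odd $N$,
$$
D_{2^h}S^N\simeq\Sigma^{N-h}L(h)_N. \tag{2.3}
$$
This equivalence comes from a natural transformation. Under it, $E^{2m}$ corresponds to the map $a:L(h)_N\to L(h)_{N+2m}$ induced by $S^0\to S^{2m\bar\rho}$. By [AD] and [MP], $L(h)_1$ is a stable retract of $B\Gamma_+$.

We set
$$
Y_N=\Sigma^{h-N}\Phi S^N,\qquad Z_N=\widehat{L(h)_N}.
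$$
Then (2.2) and (2.3) give maps $\iota_N:Z_N\to Y_N$ with $E^{2m}\iota_N=\iota_{N+2m}\,a$. If $r(N,m)\le r$, applying $\Phi$ gives a map
$$
\varphi:Y_{N+2m}\to Y_N\quad\text{with}\quad E^{2m}\varphi=2^r. \tag{2.4}
$$

We use three facts about the $K(h)$-local category.

- For a finite group, the norm map from homotopy orbits to homotopy fixed points is an equivalence [GS], [HSa].
- A spectrum with finite-dimensional $K(h)$-homology is dualizable [HSt, Theorem 8.6].
- There is a tower $\cdots\to V_2\to V_1$ of generalized Moore spectra of type $h$ under the sphere spectrum $\mathbb S$, such that $X\simeq\operatorname{holim}V_i\wedge X$ for every $K(h)$-local $X$ [HSt, §§4, 7].

Let $\mathbf E$ be a Lubin–Tate theory of height $h$ with finite residue field. Then $\mathbf E_*V_i=\mathbf E_*/J_i$, where $J_i=(2^{a_0},v_1^{a_1},\dots,v_{h-1}^{a_{h-1}})$ and all the exponents tend to infinity with $i$. Let $\mathbf R=\mathbf E^{hG}$ for a finite subgroup $G$ of the extended Morava stabilizer group. We write $\mathbf R(X)$ and $\mathbf E(X)$ for the $K(h)$-localized smash products with $X$, and $\mathbf E_*X=\pi_*\mathbf E(X)$.

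**Lemma 2.1.** *Let $x\in\mathbf E_q$. Suppose that, for every $i$, the class of $x$ modulo $J_i$ lies in the image of $\pi_q(V_i\wedge\mathbf R)$. Then $x$ lies in the image of $\pi_q\mathbf R$.*

**Proof.** The homotopy fixed point spectral sequence for $V_i\wedge\mathbf R$ is finite in each bidegree and has a horizontal vanishing line on some page. So $\pi_q(V_i\wedge\mathbf R)$ is finite. The lifts of $x$ therefore form a tower of nonempty finite sets, and this tower has a compatible element. It comes from $\pi_q\mathbf R$ by the Milnor sequence. Its image is $x$, since $\mathbf E_q$ is separated for the ideals $J_i$. $\square$

Two choices of $\mathbf R$ will be used.

**(A)** Let $h=2$, let $\mathbf E$ be associated with the supersingular elliptic curve over $\mathbb F_4$, and let $G=G_{48}$. Then $\mathbf R=L_{K(2)}\mathrm{TMF}$. String bundles are $\mathbf R$-orientable [AHR]. We have $\mathbf E_{24k}^G=\mathbb Z_2[[j]]\Delta^k$. By [Ho, Proposition 4.6] and [Ba], after completion at $(2,j)$,
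$$
\operatorname{Im}(\pi_{24k}\mathbf R\to\mathbf E_{24k})\subset(8,j)\Delta^k\qquad(k\text{ odd}). \tag{2.5}
$$

**(B)** Let $h$ be arbitrary, let $\mathbf E$ be associated with the Honda formal group over $\mathbb F_{2^h}$, and let $G=\{\pm1\}$. Hahn and Shi [HS] proved that $\mathbf E$ is Real oriented and computed the homotopy fixed point spectral sequence. We need three consequences.

- The Euler class $x\in\mathbf E^0(P^\infty)$ of the complexified canonical line bundle can be chosen in the image of $\mathbf R^0(P^\infty)$.
- If $q\equiv2^{h+1}\bmod2^{h+2}$, every unit in $\mathbf E_q$ supports a nonzero differential $d_{2^{h+1}-1}$ [HS, Theorem 1.2]. So no such unit comes from $\pi_q\mathbf R$.
- There is a unital map $ER(h)\to\mathbf R$ from the real Johnson–Wilson spectrum. Kitchloo and Wilson [KW] proved that $2^{h+1}\xi$ is $ER(h)$-orientable for every real vector bundle $\xi$. Hence it is $\mathbf R$-orientable.

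## 3. Splitting of the top layer

The map $\varphi$ in (2.4) need not respect the Goodwillie filtration. In this section we construct a retraction which extracts from $\varphi$ a map between top layers.

Let $V$ be a finite spectrum of type $h$ with a map $u:\mathbb S\to V$, and let $n\ge1$. Group actions are understood in the Borel sense.

**Lemma 3.1.** *There are a finite spectrum $W_0$ of type at least $h$ and a map $\mathbb S\to W_0$ such that $u:\mathbb S\to\widehat V$ extends to a $\Sigma_n$-equivariant map $W_0^{\wedge n}\to\widehat V$. Here $\Sigma_n$ acts trivially on $\widehat V$.*

**Proof.** By [K2, §2], there is a sequence $F_1\to F_2\to\cdots$ of finite spectra of type at least $h$ over $\mathbb S$, such that $\operatorname{hocolim}F_k\to\mathbb S$ is a $K(h)$-equivalence. The equivariant map $\operatorname{hocolim}F_k^{\wedge n}\to\mathbb S$ is then a $K(h)$-equivalence too.

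Let $DF_k$ be the Spanier–Whitehead dual. By duality and the norm equivalence, the group of equivariant maps $(DF_k)^{\wedge n}\to\widehat V$ is
$$
\pi_0\,L_{K(h)}\bigl(V\wedge(F_k^{\wedge n})_{h\Sigma_n}\bigr).
$$
Since $V$ has type $h$, we have $L_{K(h)}(V\wedge X)\simeq V\wedge L_hX$, and the $\mathbf E$-localization $L_h$ is smashing. So $X\mapsto\pi_0L_{K(h)}(V\wedge X)$ preserves sequential homotopy colimits. The colimit of the displayed groups is therefore
$$
\pi_0L_{K(h)}(V\wedge B\Sigma_{n+})\cong\pi_0\,\widehat V^{\,h\Sigma_n}.
$$
The class of $u$ comes from some stage $k$, and we take $W_0=DF_k$. $\square$

**Lemma 3.2.** *Let $W$ be a finite pointed complex with a $K(h)$-equivalence $v:\Sigma^dW\to W$, where $d>0$. Then*
$$
\iota:\widehat{D_n(A\wedge W)}\to\Phi P_n(A\wedge W)
$$
*has a left inverse which is natural in the finite pointed complex $A$.*

**Proof.** Put $H(A)=\Phi P_n(A\wedge W)$. This is a reduced $n$-excisive functor to $K(h)$-local spectra, with layers $\widehat{D_k(A\wedge W)}$ for $k\le n$. The map $v$ induces a natural map $H(\Sigma^dA)\to H(A)$. It is an equivalence on each layer, and hence an equivalence.

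The $\infty$-category of finite spectra is the sequential colimit of the $\infty$-category of finite pointed complexes along $\Sigma^d$. So $H$, together with this equivalence, defines a functor $\widetilde H$ on finite spectra with $\widetilde H\circ\Sigma^\infty\simeq H$. Every strongly cocartesian cube of finite spectra comes from some stage of the colimit. Hence $\widetilde H$ is $n$-excisive, and its Goodwillie tower restricts to that of $H$.

For such a functor, the diagonal $X\to X^{\vee n}$ induces a natural map to the homotopy fixed points of the $n$-th cross effect. The composite
$$
\mathrm{cr}_n\widetilde H(X,\dots,X)_{h\Sigma_n}\longrightarrow\widetilde H(X)\longrightarrow \mathrm{cr}_n\widetilde H(X,\dots,X)^{h\Sigma_n}
$$
is the norm map [K1], and the first arrow is the inclusion of the $n$-th layer. The norm is an equivalence in the $K(h)$-local category. This gives the left inverse. $\square$

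**Proposition 3.3.** *There is an integer $w$, depending only on $V$ and $u$, and there are maps*
$$
\sigma_N:Y_N\to V\wedge Z_N\qquad(N\ge w,\ N\text{ odd})
$$
*such that*
$$
\sigma_N\iota_N=u\wedge1,\qquad \sigma_{N+2m}E^{2m}=(1\wedge a)\,\sigma_N .
$$

**Proof.** Take $n=2^h$, and let $W_0$ be as in Lemma 3.1. By the periodicity theorem [HSm], $W_0$ has a self-map of positive degree which is a $K(h)$-equivalence. For large $w$, the Freudenthal theorem realizes $\Sigma^wW_0$ by a finite complex $W$. It also realizes the self-map, and realizes $\mathbb S\to W_0$ by a map $S^w\to W$.

For a finite pointed complex $A$, consider
$$
\Phi P_n(\Sigma^wA)\longrightarrow\Phi P_n(A\wedge W)\longrightarrow\widehat{D_n(A\wedge W)}\longrightarrow V\wedge\widehat{D_n(\Sigma^wA)}.
$$
The second arrow is given by Lemma 3.2. The third is induced by the equivariant map of Lemma 3.1, through the identification
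$$
D_n(A\wedge W)\simeq\bigl(\partial_n\wedge(\Sigma^wA)^{\wedge n}\wedge W_0^{\wedge n}\bigr)_{h\Sigma_n}.
$$
By construction, the composite restricts to $u\wedge1$ on $\widehat{D_n(\Sigma^wA)}$.

The composite is a natural transformation of reduced functors of $A$. So it commutes with the suspension maps $H(A)\to\Omega^{2m}H(\Sigma^{2m}A)$ which every reduced functor $H$ possesses. Take $A=S^{N-w}$ and apply (2.2) and (2.3). $\square$

## 4. Determination of the suspension on the top layer

The restriction to $B\Gamma$ of a class in $\mathbf E^*(B\mathrm{Aff})$ is invariant under $GL_h(\mathbb F_2)$. So such a class acts on $\mathbf E^*Z_N$.

**Lemma 4.1.** *Let $N$ be odd.*

1. *The module $\mathbf E^*Z_N$ is free of rank $2^{h(h-1)/2}$ and concentrated in even degrees. Hence $Z_N$ is dualizable and $\mathbf E_*Z_N$ is the dual module.*
2. *There is a ring homomorphism $\chi:\mathbf E^*(B\mathrm{Aff})\to\mathbf E^*$, independent of $N$, such that each class $y$ acts on $\mathbf E^*Z_N$ as the scalar $\chi(y)$.*
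3. *The Euler class $e$ of $\bar\rho\otimes\mathbb C$ satisfies $\chi(e)=2\cdot(\text{unit})$.*

**Proof.** The bundle $(N-1)\bar\rho$ over $B\mathrm{Aff}$ is complex. Its Thom isomorphism commutes with the Steinberg idempotent, so $\mathbf E^*Z_N\cong\mathbf E^*Z_1$ up to an even shift. The latter module is a summand of $\mathbf E^*(B\Gamma)$, and so is finitely generated, free and even.

Let $C$ be the coefficient ring of the character theory of Hopkins, Kuhn and Ravenel. It is faithfully flat over $\mathbf E^*[1/2]$, and its invariants under $\operatorname{Aut}(\mathbb Z_2^h)$ are $\mathbf E^*[1/2]$. By [HKR, Theorem C], there is a natural isomorphism
$$
C\otimes_{\mathbf E^*}\mathbf E^*(B\Gamma^{N\bar\rho})\cong\prod_{\gamma:\mathbb Z_2^h\to\Gamma}\widetilde H^*\bigl((S^{N\bar\rho})^{\operatorname{Im}\gamma};C\bigr)^{\Gamma}.
$$
The sphere indexed by $\gamma$ has dimension $N(|\Gamma/\operatorname{Im}\gamma|-1)$. This is odd unless $\gamma$ is surjective, in which case it is zero. So the even part of the product consists of the $C$-valued functions on the set of surjections.

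The group $GL_h(\mathbb F_2)$ acts freely and transitively on this set. Since $\mathbf E^*Z_N$ is even, $C\otimes\mathbf E^*Z_N$ is the Steinberg summand of the regular representation. It has rank $2^{h(h-1)/2}$, which proves (1).

A class $y\in\mathbf E^*(B\mathrm{Aff})$ acts through its character. This character takes a single value $\chi(y)$ on the surjections, because they are conjugate in $\mathrm{Aff}$. The value is invariant under $\operatorname{Aut}(\mathbb Z_2^h)$, so it lies in $\mathbf E^*[1/2]$. Multiplication by it preserves the nonzero free module $\mathbf E^*Z_N$, so it lies in $\mathbf E^*$. This proves (2).

Finally, the restriction of $e$ to $B\Gamma$ is the product of the Euler classes of the nontrivial characters. At a surjection, its value is the product of the coordinates of the nonzero $2$-torsion points of the formal group. These are the roots of the Weierstrass polynomial of $[2](x)/x$, whose constant term is $2$ times a unit. This proves (3). $\square$

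**Proposition 4.2.** *Suppose that $2m\bar\rho$ is $\mathbf R$-orientable over $B\mathrm{Aff}$, and put $q=2m(2^h-1)$. There is a unit $\omega\in\mathbf E_q$ with the following property.*

*For each $i$ there is an integer $N_i$ such that, whenever $N\ge N_i$ is odd, $c\ge0$ and $r(N,m)\le m+c$, there is a map of $\mathbf R$-modules*
$$
g:\Sigma^q\mathbf R(Z_N)\longrightarrow V_i\wedge\mathbf R(Z_N)
$$
*whose base change to $\mathbf E$ induces multiplication by $2^c\omega$ from $\mathbf E_*Z_N$ to $\mathbf E_*Z_N/J_i$.*

**Proof.** Fix an $\mathbf R$-Thom class of $2m\bar\rho$. As it is defined over $B\mathrm{Aff}$, it gives equivalences of Steinberg summands
$$
\theta:\mathbf R(Z_{N+2m})\simeq\Sigma^q\mathbf R(Z_N).
$$
The composite $\theta a$ is the action of the corresponding Euler class. In $\mathbf E^*(B\mathrm{Aff})$, this Euler class is a unit times $e^m$. By Lemma 4.1, there is a unit $\omega\in\mathbf E_q$, independent of $N$, such that
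$$
(\theta a)_*=2^m\omega^{-1}\quad\text{on }\mathbf E_*Z_N. \tag{4.1}
$$

The ideals $J_l$ are generated by regular sequences whose exponents tend to infinity. So we can choose $l\ge i$ such that $2^my\in J_l$ implies $y\in J_i$. Apply Proposition 3.3 to $V=V_l$, and let $N_i=w$.

Let $\varphi$ be as in (2.4), with $r=m+c$, and define
$$
f=\sigma_N\,\varphi\,\iota_{N+2m}:Z_{N+2m}\longrightarrow V_l\wedge Z_N .
$$
Then
$$
(1\wedge a)f=\sigma_{N+2m}E^{2m}\varphi\,\iota_{N+2m}=2^{m+c}(u\wedge1). \tag{4.2}
$$
Put $g'=\mathbf R(f)\,\theta^{-1}$. By (4.1) and (4.2), the induced map $g'_*:\mathbf E_*Z_N\to\mathbf E_*Z_N/J_l$ satisfies
$$
2^m\omega^{-1}g'_*=2^{m+c}.
$$
Since $\mathbf E_*Z_N$ is free, the choice of $l$ gives $g'_*\equiv2^c\omega\bmod J_i$. We obtain $g$ by composing $g'$ with $V_l\to V_i$. $\square$

## 5. Determination of $r(N,m)$ for $m\le4$

In this section $h=2$ and $\mathbf R=L_{K(2)}\mathrm{TMF}$, as in (A). The group $\mathrm{Aff}$ is $\Sigma_4$.

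**Lemma 5.1.** *The bundle $8\bar\rho$ over $B\Sigma_4$ is $\mathbf R$-orientable.*

**Proof.** We first restrict to a Sylow $2$-subgroup $D$, which is dihedral of order $8$. Put $\xi=\bar\rho\otimes\mathbb C$, so that $8\bar\rho=4\xi$ and $2c_1(\xi)=0$. Then $c_1(4\xi)=0$, and $8\bar\rho$ has a spin structure with
$$
\tfrac12p_1=-c_2(4\xi)=-4c_2(\xi)-6c_1(\xi)^2 .
$$
This class vanishes, because $H^4(BD;\mathbb Z)\cong\mathbb Z/4\oplus(\mathbb Z/2)^2$. So $8\bar\rho$ is a string bundle over $BD$ and has an $\mathbf R$-Thom class there.

The group $\Sigma_4$ acts on $S^{8\bar\rho}$ by maps of degree one. Hence the transfer of this Thom class to $B\Sigma_4$ restricts on a fibre to $3$ times a generator. Since $3$ is invertible in $\mathbf R$, the transfer is a Thom class. $\square$

**Proposition 5.2.** *If $m\equiv4\bmod8$, then $r(N,m)\ge m+2$ for all sufficiently large odd $N$.*

**Proof.** Write $m=4k$ with $k$ odd. By Lemma 5.1, Proposition 4.2 applies, with $q=24k$.

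Suppose that $r(N,m)\le m+1$ for infinitely many odd $N$. For each $i$, choose such an $N\ge N_i$. Put $M=\mathbf R(Z_N)$, and let $g:\Sigma^qM\to V_i\wedge M$ be the map of Proposition 4.2 with $c=1$.

By Lemma 4.1, $M$ is dualizable among $K(2)$-local $\mathbf R$-modules. So $g$ has a trace
$$
\Sigma^q\mathbf R\longrightarrow V_i\wedge M\wedge_{\mathbf R}M^\vee\longrightarrow V_i\wedge\mathbf R,
$$
which is an element of $\pi_q(V_i\wedge\mathbf R)$.

Base change to $\mathbf E$ is symmetric monoidal, and so preserves traces. It takes $M$ to a free module of rank $2$ on even generators, and it takes $g$ to the scalar $2\omega$. Hence the image of the trace in $\mathbf E_q/J_i$ is $4\omega$.

This holds for every $i$, with the same $\omega$. By Lemma 2.1, $4\omega$ lies in the image of $\pi_{24k}\mathbf R$. In particular $4\omega$ is $G$-invariant. So is $\omega$, since $\mathbf E_*$ is torsion-free. Thus $\omega=b(j)\Delta^k$, where $b(j)$ is a unit of $\mathbb Z_2[[j]]$. The constant term of $b(j)$ is odd, so $4b(j)\notin(8,j)$. This contradicts (2.5). $\square$

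**Proof of Theorem 1.1.** The last assertion is Proposition 5.2. Its case $m=4$ gives $r(N,4)\ge6=s(N,4)$ for large odd $N$, and so $r(N,4)=6$. For $1\le m\le3$, (2.1) and (1.2) give
$$
6=r(N,4)\le r(N,m)+r(N+2m,4-m)\le s(N,m)+s(N+2m,4-m)=6 .
$$
All the inequalities are therefore equalities, and $r(N,m)=s(N,m)$. $\square$

**Proof of Corollary 1.3.** For $k\ge2$, consider the fibration
$$
\Omega^kS^N\xrightarrow{\ E^8\ }\Omega^{k+8}S^{N+8}\xrightarrow{\ \partial\ }\Omega^{k-1}F .
$$
By Theorem 1.1, the $32$-nd power map of the middle space does not lift to $\Omega^kS^N$. So $\partial\circ32$ is essential. Since $\partial$ is a loop map, $32\circ\partial$ is essential, which proves (1).

For (2) we may increase $k$, so assume $k>N$. Then $\Omega^{k+8}S^{N+8}$ and $\Omega^{k-1}F$ have finite homotopy groups. The first has a CW model with finite skeleta, and there is no essential phantom map from it to the second. Hence $\partial\circ32$ is essential on some finite skeleton $A$. The adjoint of the inclusion of $A$ is the required element $\alpha$. $\square$

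## 6. The case of arbitrary $m$

For $h\ge3$ the rank in Lemma 4.1 is divisible by a high power of $2$, and a trace loses too much information. We use a matrix coefficient instead. In this section $\mathbf R=\mathbf E^{h\{\pm1\}}$, as in (B).

**Lemma 6.1.** *There are maps of $\mathbf R$-modules*
$$
\mathbf R\xrightarrow{\ \alpha\ }\mathbf R(Z_1)\xrightarrow{\ \beta\ }\mathbf R
$$
*such that the image $\lambda$ of $\beta\alpha$ in $\mathbf E_0$ is a unit.*

**Proof.** The monomials $x_1^{i_1}\cdots x_h^{i_h}$ with $0\le i_t<2^h$ form a basis of $\mathbf E^0(B\Gamma)$. By (B), they come from $\mathbf R^0(B\Gamma)$. So the function spectrum $F(B\Gamma_+,\mathbf E)$ is equivariantly a finite sum of copies of $\mathbf E$. Taking homotopy fixed points shows that $F(B\Gamma_+,\mathbf R)$ is a free $\mathbf R$-module on generators of degree $0$. The same holds for its dual $\mathbf R(B\Gamma_+)$.

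Now $\mathbf R(Z_1)$ is a retract of $\mathbf R(B\Gamma_+)$, and so is defined by an idempotent matrix over $\pi_0\mathbf R$. By Lemma 4.1(1), this matrix is nonzero modulo the maximal ideal of $\mathbf E_0$. Any entry which is nonzero modulo that ideal provides $\alpha$ and $\beta$. $\square$

**Proof of Theorem 1.2.** First let $m$ be even, and take $h=\nu_2(m)$. Then $2^{h+1}$ divides $2m$, so $2m\bar\rho$ is $\mathbf R$-orientable by (B). Proposition 4.2 applies, and
$$
q=2m(2^h-1)\equiv2^{h+1}\bmod2^{h+2}.
$$

Suppose that $r(N,m)\le m$ for infinitely many $N\equiv1\bmod2m$. For each $i$, choose such an $N\ge N_i$, and let $g$ be the map of Proposition 4.2 with $c=0$.

The bundle $(N-1)\bar\rho$ is also $\mathbf R$-orientable over $B\mathrm{Aff}$. So $\mathbf R(Z_N)$ is a suspension of $\mathbf R(Z_1)$, and we may regard $g$ as a map $\Sigma^q\mathbf R(Z_1)\to V_i\wedge\mathbf R(Z_1)$. It still induces the scalar $\omega$. The composite
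$$
(1\wedge\beta)\circ g\circ\Sigma^q\alpha\in\pi_q(V_i\wedge\mathbf R)
$$
then has image $\lambda\omega$ in $\mathbf E_q/J_i$.

By Lemma 2.1, the unit $\lambda\omega\in\mathbf E_q$ comes from $\pi_q\mathbf R$. This contradicts (B), and proves the theorem for even $m$.

Now let $m$ be odd, and let $N\equiv1\bmod2(m+1)$ be large. Then $N+2m\equiv3\bmod4$. The even case, (2.1) and (1.1) give
$$
m+2\le r(N,m+1)\le r(N,m)+r(N+2m,1)\le r(N,m)+1 .
$$
Hence $r(N,m)\ge m+1$. $\square$
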